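\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\HH}{\mathbb{H}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Aff}{\mathcal{A}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{spt}

\begin{document}

\title{On the stability of spherical Voronoi partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every spherical Voronoi partition of $\R^n$, $\S^n$ or $\HH^n$, $n\ge2$, is stable, whatever the number of its cells and whatever its singularities. Milman and Xu obtained this for $n\ge3$ and for those regular partitions which a M\"obius map makes flat. By passing to connected components and using simple connectedness, we deduce an affirmative answer to Kusner's question on the stability of clusters with spherical interfaces in three cases. In $\R^3$ these are clusters with at most four bubbles, clusters without tetrahedral points, and clusters with coplanar centers. We also find a stable cluster in $\R^3$ which traps an empty chamber.
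\end{abstract}

\section{Introduction}

Let $n\ge2$, let $\ip{\cdot,\cdot}$ be the form of signature $(+,\ldots,+,-)$ on Minkowski space $\R^{n+1,1}$, and let $\LL$ be the future light cone. Fix $P\ne0$ with $K:=-\ip{P,P}\in\{1,0,-1\}$, future-pointing if $K\ge0$. With its induced metric $g$, the section
\[
M:=\{x\in\LL:\ip{P,x}=-1\}
\]
is the model space $\S^n$, $\R^n$ or $\HH^n$ of curvature $K$. Identifying points on the same ray embeds each of these conformally in $\S^n$, by stereographic projection. The non-empty sets $\{x\in M:\ip{s,x}=0\}$ with $s$ spacelike are the generalized spheres. In $\R^n$ they are the spheres and hyperplanes.

Given $s_1,\ldots,s_q\in\R^{n+1,1}$, put $u_i:=\ip{s_i,\cdot}$ and define cells and interfaces in $M$ by
\[
\Omega_i:=\{u_i>u_l\ \ \forall l\ne i\},\qquad \Sigma_{ij}:=\{u_i=u_j>u_l\ \ \forall l\ne i,j\}.
\]
If no cell is empty, $\Omega=(\Omega_1,\ldots,\Omega_q)$ is called a \emph{spherical Voronoi partition}. Its boundary is $\Sigma:=\cup_i\partial\Omega_i$. We attach to it the surface tensions $\sigma_{ij}$, the normalized pressures $k_i$ and the energy $A$ given by
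\[
\sigma_{ij}:=\ip{s_i-s_j,s_i-s_j}^{1/2},\qquad k_i:=-\ip{s_i,P},\qquad A:=\sum_{i<j}\sigma_{ij}\H^{n-1}(\Sigma_{ij}).
\]
General tensions model immiscible fluids. Soap bubbles correspond to the case that $\sigma_{ij}=1$ whenever $\Sigma_{ij}\ne\emptyset$. Then $A$ is the usual total perimeter, and we recover the class introduced by Milman and Neeman \cite{MN-Structure}. The partition is \emph{standard} if $\sigma_{ij}=1$ for all $i\ne j$.

For a smooth compactly supported vector field $X$, let $\delta^m_XA$ and $\delta^m_XV_i$ be the $m$-th derivatives at time $0$ of the energy and of the volume of $\Omega_i$ along the flow of $X$. The tensions are held fixed, and both quantities are measured in a bounded neighborhood of $\supp X$. We always have $\delta^1_XA=(n-1)\sum_ik_i\delta^1_XV_i$ (see Proposition \ref{prop:Q}), and $\Omega$ is called \emph{stable} if
\[
\delta^1_XV_i=0\ \ \forall i\quad\Longrightarrow\quad Q(X):=\delta^2_XA-(n-1)\sum_ik_i\,\delta^2_XV_i\ \ge\ 0 .
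\]

We prove the following.

\begin{thm}\label{thm:main}
For all $n\ge2$ and $q\ge2$, \textbf{every} spherical Voronoi $q$-partition of $\R^n$, $\S^n$ or $\HH^n$ is \textbf{stable}.
\end{thm}

\begin{rem}
The cells may be disconnected or have infinite volume, and nothing is assumed about the way they meet. The theorem extends to locally finite partitions with infinitely many cells, by discarding the cells which miss a bounded neighborhood of $\supp X$.

Some global hypothesis is needed. The interfaces of an equilibrium cluster in the plane are always circular arcs, yet Weaire, Cox and Graner \cite{WCG} found that a ring of bubbles around a central one can buckle.
\end{rem}

Kusner asked whether a cluster in $\R^3$ must be stable if its interfaces are spherical and meet according to Plateau's laws \cite[Problem 3]{SullivanMorgan}. This hypothesis is local, and we formulate it in every dimension as follows. A compact set $\Sigma\subset M$ is a \emph{spherical Plateau cluster} if near each $x\in\Sigma$ it agrees with the boundary of a standard partition all of whose cells meet at $x$. For $n=3$ this is Kusner's hypothesis. Indeed, three spheres meeting along a circle at $120^\circ$ are defined by unit vectors with $s_{12}+s_{23}+s_{31}=0$, and at a tetrahedral point the four such relations mean that $s_{ij}=s_i-s_j$. The \emph{components} of the cluster are the connected components of $M\setminus\Sigma$, the exterior included.

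\begin{corollary}\label{cor:Kusner}
A spherical Plateau cluster in $\R^n$, $\S^n$ or $\HH^n$, with its components taken as cells, is stable in each of the following cases:
\begin{enumerate}[(a)]
\item It has at most $n+2$ components.
\item $n\ge3$, and at most three components meet at any point.
\item $n=3$, and the spheres carrying its interfaces are orthogonal to one fixed sphere or plane.
\end{enumerate}
\end{corollary}

Cases (b) and (c) allow any number of bubbles. We make no claim about spherical clusters which are not Voronoi.

In Theorem \ref{thm:main}, air may pass freely between the components of a cell. This leads to the next corollary. It shows that, for a general number of bubbles, stability alone can prove neither Heppes' conjecture that the cells of a minimizer are connected \cite[Problem 5]{SullivanMorgan} nor the absence of empty chambers. Planar clusters with a cavity were studied in \cite{Cavity}.

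\begin{corollary}\label{cor:chamber}
There is a cluster of $50$ bubbles in $\R^3$, with spherical interfaces obeying Plateau's laws, which traps an empty chamber and is stable with only the $50$ volumes constrained. There is also such a stable cluster with a disconnected bubble in place of the empty chamber.
\end{corollary}

The closest earlier result is due to Milman and Xu \cite{MilmanXu} (see also the survey \cite{Milman-Survey}), who used spherical Voronoi partitions to extend Kusner's question to all three model spaces. For $n\ge3$ and unit tensions they proved stability, under some technical assumptions, of the regular spherical Voronoi partitions which are \emph{M\"obius-flat}. This means that a M\"obius map of $\S^n$ makes all interfaces totally geodesic. Standard partitions have this property, but it forces any two of the supporting spheres to cross or coincide. It already fails for a straight chain of three equal bubbles, whose end spheres are tangent. Theorem \ref{thm:main} removes these restrictions and so settles the question for the whole Voronoi class.

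Stability also follows from minimality, when that is known. In $\R^n$ and $\S^n$ the minimality of standard bubbles, proved for few bubbles in \cite{MN-Structure}, has recently been obtained in full by Wang \cite{Wang}, by Lu, Wang, Xia and Zhang \cite{LWXZ} and by Z.-F.~Xu \cite{Xu}. These results concern standard partitions only, and we do not use them.

\subsection{Ingredients of proof}

To get from Kusner's local hypothesis to a global one, we borrow the strategy by which Milman and Neeman \cite{MN-Connected} showed that a minimizing cluster has connected boundary. They treat every connected component as a cell of its own, and let simple connectedness of the ambient space dictate how these cells fit together. We will not need their sliding argument. In our setting the outcome is the following.

\begin{thm}[From local to global]\label{thm:topology}
Let $\Omega_1,\ldots,\Omega_q$ be the \textbf{connected components} of a spherical Plateau cluster in $\S^n$. There are $s_1,\ldots,s_q\in\R^{n+1,1}$ such that near each point $x$, the $\Omega_i$ form the Voronoi partition generated by $\{s_i:x\in\overline{\Omega_i}\}$, and these $s_i$ are at pairwise distance $1$.

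In each of the cases (a), (b), (c), the $\Omega_i$ form the Voronoi partition generated by $s_1,\ldots,s_q$ on \textbf{all} of $\S^n$.
\end{thm}

The first assertion is a version of Maxwell's lifting of a network in equilibrium. For planar foams see Moukarzel \cite{Moukarzel}, and for clusters with a hyperplane of symmetry see \cite{MN-Structure}, where convexity in a projective chart is also used to obtain the Voronoi property.

\medskip

The proof of Theorem \ref{thm:main} takes place one dimension higher. The quadric $M$ bounds a convex set in the hyperplane $\{\ip{P,x}=-1\}$, and the affine functions $u_i$ cut this set into convex pieces. For the ball and $q\le n+2$, such flat partitions are studied in \cite{Wang,LWXZ,Xu} by means of displacement convexity, a Reilly identity and the Brunn--Minkowski inequality, respectively, in order to bound first moments.

We observe that stability itself is a Poincar\'e inequality on the boundary of this convex set, of the kind found by Colesanti \cite{Colesanti}, for a matrix-valued weight carried by the flat walls. To avoid all analysis at the junctions, we replace $\max_iu_i$ by $\beta^{-1}\log\sum_ie^{\beta u_i}$. The resulting smooth weight is log-concave in the sense of Nakano, a notion studied by Raufi \cite{Raufi} and Cordero-Erausquin \cite{Cordero}. This is the real form of the classical Nakano semi-positivity of the Fubini--Study metric. The proof of Colesanti's inequality by Kolesnikov and Milman \cite{KolesnikovMilman}, through Reilly's formula, then adapts to our weight, and we let $\beta\to\infty$.

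Section \ref{sec:topology} proves Theorem \ref{thm:topology}. Section \ref{sec:prelim} derives a formula for $Q$ with no junction terms. Section \ref{sec:convexity} proves Theorem \ref{thm:main} and its corollaries.

\section{Topology -- proof of Theorem \ref{thm:topology}}\label{sec:topology}

A standard partition is a M\"obius image of a partition of $\S^n$ into convex cells. Hence every point has a neighborhood in which the local cells of the cluster are connected. By compactness there are finitely many components.

\begin{proof}[Proof of the first assertion]
Call a continuous function on an open set $U\subset\S^n$ a \emph{potential} if it has the following two properties. On each component of $U\setminus\Sigma$ it is of the form $\ip{s,\cdot}$. When an interface is crossed, $s$ increases by the unit vector $e$ for which $\ip{e,\cdot}$ vanishes on the interface and is positive on the side being entered.

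Potentials exist near every point: take the maximum of the functions defining the local standard partition. Two potentials on a connected open set differ by a single function $\ip{s,\cdot}$. Indeed, the difference of their vectors does not jump across interfaces, and the rest of $\Sigma$ has codimension $2$. The germs of potentials therefore form a covering space of $\S^n$. As $\S^n$ is simply connected, there is a global potential $u$.

Since $\Omega_i$ is connected, $u=u_i=\ip{s_i,\cdot}$ on $\Omega_i$ for a single vector $s_i$. Near any point these vectors are a common translate of those of the local standard partition, which proves the assertion.
\end{proof}

For the second assertion it is enough to show that
\begin{equation}\label{eq:goal}
u=\max_iu_i\ \text{ on }\S^n,\qquad\text{and the $s_i$ are distinct.}
\end{equation}
Indeed, $u_i-u_j$ then takes both signs, so $s_i-s_j$ is spacelike and $u_i-u_j$ changes sign at each of its zeros. Hence $u_i>u_j$ on the open set $\Omega_i$. At points of $\Sigma$ the maximum is attained at least twice, so $\Omega_i$ is exactly the $i$-th Voronoi cell.

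\begin{proof}[Proof of \eqref{eq:goal} in cases (a) and (c)]
Normalize $s_1=0$ and extend $u$ to $\LL$ by homogeneity. There is a vector $T\ne0$ orthogonal to all $s_i$. In case (a) this follows by counting dimensions. In case (c) take the spacelike vector defining the fixed sphere, which is orthogonal to $s_i-s_j$ whenever $\Omega_i$ and $\Omega_j$ are adjacent.

The vector $T$ provides charts in which every $u_i$ is affine:
\begin{itemize}
\item If $T$ is timelike, projection along $T$ maps $\LL$ onto $\R^{n+1}\setminus\{0\}$.
\item If $T$ is null, which we may take future-pointing, use the Euclidean space $\{x\in\LL:\ip{T,x}=-1\}$.
\item If $T$ is spacelike, projection along $T$ maps each of the halves $\LL_\pm:=\LL\cap\{\pm\ip{T,x}>0\}$ onto the open solid light cone of $T^\perp$.
\end{itemize}
In each chart $u$ is locally a maximum of affine functions, and hence convex. (In the first case, argue on lines missing the origin and use continuity.) If $\Omega_i$ meets the chart, then $u_i$ is a supporting function of $u$, so $u_i\le u$ there. Moreover, the interior of the convex set $\{u=u_i\}$ is connected and misses $\Sigma$, so it is precisely the part of $\Omega_i$ in the chart. This proves \eqref{eq:goal}, unless $T$ is spacelike and some $\Omega_i$ misses one of the halves.

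Suppose that this happens. Reflection in $T^\perp$ preserves every $u_j$. By the first assertion, a component whose closure meets $T^\perp$ is therefore symmetric near such a point, and meets both halves. So $\overline{\Omega_i}$ is a compact subset of an open hemisphere. Regard this hemisphere as $\HH^n$. Its projective chart above is the Klein model, so $\overline{\Omega_i}$ is a compact convex hyperbolic polytope.

In case (a), distinct facets belong to distinct neighbors, so the polytope is a simplex and $q=n+2$. Any two facets meet, so all the $s_j$ are at pairwise distance $1$. They then span a spacelike hyperplane and $T$ is timelike, a contradiction.

In case (c), every vertex is a tetrahedral point, so all angles of all faces equal $\arccos(-1/3)>3\pi/5$. By Euler's formula some face has $m\le5$ sides. The angle sum of this hyperbolic polygon is less than $(m-2)\pi\le3m\pi/5$, again a contradiction.
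\end{proof}

\begin{proof}[Proof of \eqref{eq:goal} in case (b)]
The triple points form a compact $(n-2)$-manifold. Each of its components $\gamma$ is open and closed in a round sphere $\{u_i=u_j=u_l\}$, and is thus that whole sphere, as $n\ge3$.

Fix $i$. Let $\Phi$ be a face of $\Omega_i$, that is, a connected component of its interface with some $\Omega_j$. Then $\Phi$ is the sphere $\{u_i=u_j\}$ with pairwise disjoint closed caps removed. There is one cap $\{u_l\ge u_i=u_j\}$ for each boundary component $\gamma$ of $\Phi$, where $\Omega_l$ is the third component along $\gamma$. Put
\[
L_\gamma:=\{u_l\ge u_j\ge u_i\}\ \subset\ \{2u_l\ge u_i+u_j,\ u_j\ge u_i\}.
\]
The vector $2s_l-s_i-s_j$ is orthogonal to $s_j-s_i$. So in the Poincar\'e ball $\{u_j>u_i\}$, the set on the right is the closed half-space spanned by the cap. Half-spaces spanned by disjoint caps are disjoint, hence so are the $L_\gamma$. The boundary of
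\[
W_\Phi:=\{u_j>u_i\}\setminus\cup_\gamma L_\gamma
\]
therefore consists of $\Phi$ and the discs $D_\gamma:=\{u_l=u_j\ge u_i\}$.

The sets $W_\Phi$ and $\Omega_i$ lie on opposite sides of $\Phi$. Each $\gamma\subset\partial\Omega_i$ bounds exactly two faces of $\Omega_i$, and their sets $W_\Phi$ lie on opposite sides of $D_\gamma$. So all jumps of $1_{\Omega_i}+\sum_\Phi1_{W_\Phi}$ cancel, and this function is almost everywhere equal to a positive constant.

A point at which $u_i=\max_ju_j$ lies in no $W_\Phi$, so almost every such point lies in $\Omega_i$. As this holds for every $i$, we get $u=\max_ju_j$ almost everywhere, and everywhere by continuity. If $s_i=s_j$, then almost every point of $\Omega_j$ lies in $\Omega_i$, so $i=j$.
\end{proof}

\section{Geometric preliminaries}\label{sec:prelim}

\subsection{Model spaces}

Let $\Aff:=\{\ip{P,x}=-1\}$, an affine space of dimension $n+1$. The future causal vectors in $\Aff$ form a convex set $\mathcal C$ with boundary $M$. Along $M$ define
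\[
N:=Kx-P .
\]
Then $\ip{N,P}=0$ and $\ip{N,x}=1$, so $N$ is tangent to $\Aff$ and points out of $\mathcal C$. Write $D$ for the flat derivative and $\nabla$ for the Levi-Civita connection of $M$. The normal space of $M$ in $\R^{n+1,1}$ is spanned by $x$ and $P$. Differentiating $\ip{Y',x}=\ip{Y',P}=0$ gives, for tangent fields $Y,Y'$,
\begin{equation}\label{eq:Gauss}
D_YY'=\nabla_YY'-g(Y,Y')N,\qquad D_YN=KY .
\end{equation}
In particular, contracting a constant volume form of $\Aff$ with $N$ gives a parallel form on $M$. We normalize Lebesgue measure on $\Aff$ so that this is the Riemannian volume.

For $u=\ip{s,\cdot}$ and $k=-\ip{s,P}$, set $b:=D_Nu=k+Ku$. Then
\begin{equation}\label{eq:Hess}
\nabla^2u=-b\,g,\qquad\nabla b=K\nabla u,\qquad|\nabla u|^2=\ip{s,s}\ \text{ on }\{u=0\}.
\end{equation}
The last identity holds since, where $u=0$, the normal part of $s$ is a multiple of the null vector $x$.

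\subsection{Variations of a Voronoi partition}

Fix a spherical Voronoi partition. Write $u_{ij}:=u_i-u_j$, and similarly $s_{ij},k_{ij},b_{ij}$. As no cell is empty, $u_{ij}$ takes both signs, so $s_{ij}$ is spacelike and $\sigma_{ij}>0$. On $\Sigma_{ij}$ we have
\begin{equation}\label{eq:jump}
\nabla u_{ij}=-\sigma_{ij}\n,\qquad b_{ij}=k_{ij},
\end{equation}
where $\n=\n_{ij}$ is the unit normal pointing from $\Omega_i$ to $\Omega_j$.

No three of the $s_i$ are collinear, since the middle one would have an empty cell. Hence the points where three of the $u_i$ agree lie in finitely many closed submanifolds of codimension at least $2$. For smooth compactly supported fields $Z_i$, the divergence theorem thus reads
\begin{equation}\label{eq:div}
\sum_i\int_{\Omega_i}\dv Z_i=\sum_{i<j}\int_{\Sigma_{ij}}\ip{Z_i-Z_j,\n}.
\end{equation}

\begin{proposition}\label{prop:Q}
Let $X$ be smooth and compactly supported. On $\Sigma_{ij}$ write $X=f\n+X^\top$, let $\{\tau_a\}$ be an orthonormal tangent frame, and put
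\[
\psi:=f\dv X-\ip{\nabla_XX,\n}=f\dv_\Sigma X-\ip{\nabla_{X^\top}X,\n}.
\]
Then $\delta^1_XA=(n-1)\sum_ik_i\delta^1_XV_i$, and
\begin{equation}\label{eq:Q}
Q(X)=\sum_{i<j}\int_{\Sigma_{ij}}\Big[\sigma_{ij}\Big(\sum_a\ip{\nabla_{\tau_a}X,\n}^2-(n-1)Kf^2\Big)-k_{ij}\psi\Big].
\end{equation}
In particular, $Q(X)$ depends only on the restriction of $X$ to $\Sigma$.
\end{proposition}

\begin{proof}
Let $B:=\nabla X$, so that $BY=\nabla_YX$. Put $e_2(B):=\frac12((\tr B)^2-\tr B^2)$, and consider the Newton tensors
\[
T_1:=(\tr B)\,\mathrm{Id}-B,\qquad T_2:=e_2(B)\,\mathrm{Id}-T_1B .
\]
Their traces are $(n-1)\tr B$ and $(n-2)e_2(B)$. If $B_\Sigma$ is the compression of $B$ to $\n^\perp$, then
\[
\ip{T_1\n,\n}=\dv_\Sigma X,\qquad\ip{T_2\n,\n}=e_2(B_\Sigma),\qquad\ip{T_1X,\n}=\psi .
\]
The curvature identity $(\nabla_YB)Y'-(\nabla_{Y'}B)Y=K(\ip{X,Y'}Y-\ip{X,Y}Y')$ gives, for every field $Y$,
\begin{align*}
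\dv(T_1Y)&=\tr(T_1\nabla Y)-(n-1)K\ip{X,Y},\\
\dv(T_2Y)&=\tr(T_2\nabla Y)-(n-2)K\ip{X,T_1Y}.
\end{align*}
For $u$ and $b$ as in \eqref{eq:Hess}, it follows that
\begin{align*}
\dv(T_1\nabla u)&=-(n-1)(K\,Xu+b\tr B)=-(n-1)\dv(bX),\\
\dv(T_2\nabla u)&=-(n-2)\big(K\ip{X,T_1\nabla u}+b\,e_2(B)\big),\\
\dv(b\,T_1X)&=K\ip{\nabla u,T_1X}+2b\,e_2(B)-(n-1)Kb|X|^2,\\
\dv\big((Xu)X-|X|^2\nabla u\big)&=2\ip{X,T_1\nabla u}-\ip{\nabla u,T_1X}+(n-1)b|X|^2 .
\end{align*}
Hence both of the fields
\[
T_1\nabla u+(n-1)bX,\qquad 2T_2\nabla u+(n-2)\big(b\,T_1X+K(Xu)X-K|X|^2\nabla u\big)
\]
are divergence-free. Using them in \eqref{eq:div} with $u=u_i$, and recalling \eqref{eq:jump}, we obtain
\begin{align}
\sum_{i<j}\int_{\Sigma_{ij}}\sigma_{ij}\dv_\Sigma X&=(n-1)\sum_{i<j}\int_{\Sigma_{ij}}k_{ij}f,\label{eq:first}\\
\sum_{i<j}\int_{\Sigma_{ij}}\sigma_{ij}\big(2e_2(B_\Sigma)-(n-2)K|X^\top|^2\big)&=(n-2)\sum_{i<j}\int_{\Sigma_{ij}}k_{ij}\psi.\label{eq:second}
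\end{align}
Identity \eqref{eq:first} is the claim about the first variation.

By the usual pointwise formula (see \cite[\S9]{Simon}), the second derivative of the area element along the flow of $X$ is
\[
\dv_\Sigma(\nabla_XX)+2e_2(B_\Sigma)+\sum_a\ip{\nabla_{\tau_a}X,\n}^2-K\big((n-1)f^2+(n-2)|X^\top|^2\big).
\]
Also, $\delta^2_XV_i=\int_{\Omega_i}\dv(X\dv X)$. By \eqref{eq:first} applied to $\nabla_XX$, the first term above and the volume terms together contribute $-(n-1)\sum\int k_{ij}\psi$ to $Q(X)$. Adding \eqref{eq:second} yields \eqref{eq:Q}.
\end{proof}

\section{Convexity -- proof of Theorem \ref{thm:main}}\label{sec:convexity}

In this section $u:=(u_1,\ldots,u_q)$ denotes an affine map $\Aff\to\R^q$, and $b:=D_Nu$. Repeated Greek indices are summed. For $\beta>0$, define at each point of $\Aff$ the probability vector $p$ and the bilinear form $h$ by
\[
p_i:=\frac{e^{\beta u_i}}{\sum_le^{\beta u_l}},\qquad h(\xi,\eta):=\beta\sum_ip_i\bar\xi_i\bar\eta_i=\beta\sum_{i<j}p_ip_j(\xi_i-\xi_j)(\eta_i-\eta_j),
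\]
where $\xi,\eta\in\R^q$ and $\bar\xi_i:=\xi_i-\sum_lp_l\xi_l$. The form $h$ is positive definite on $E:=\R^q/\R(1,\ldots,1)$. If $Y$ is a tangent vector of $\Aff$ and $c:=D_Yu$, then direct differentiation gives
\begin{equation}\label{eq:dh}
\sum_i\xi_iD_Yp_i=h(c,\xi),\qquad(D_Yh)(\xi,\eta)=\beta^2\sum_ip_i\bar c_i\bar\xi_i\bar\eta_i .
\end{equation}
Note that the last expression is symmetric in $c,\xi,\eta$.

\begin{proposition}\label{prop:Colesanti}
Let $G\in C_c^\infty(M;E)$. Let $C\subset\Aff$ be a compact convex body with smooth boundary which coincides with $\mathcal C$ near $\supp G$. Define $F:=\int_Ch$, a positive definite form on $E$, and $y:=\int_Mh(G,\cdot)\in E^*$. Then
\begin{equation}\label{eq:Colesanti}
\int_M\Big[h(\partial_\alpha G,\partial_\alpha G)-nK\,h(G,G)-(D_Nh)(G,G)\Big]\ \ge\ -F^{-1}(y,y),
\end{equation}
where $\partial_\alpha$ is the derivative along an orthonormal frame $\{e_\alpha\}$ of $M$.
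\end{proposition}

\begin{proof}
Fix Euclidean coordinates $x^\mu$ on $\Aff$, compatible with our Lebesgue measure, and put $c_\mu:=\partial_\mu u$. Define $\Gamma_\mu\in\mathrm{End}(E)$ by $\partial_\mu h=h(\Gamma_\mu\cdot,\cdot)$. By \eqref{eq:dh}, $\Gamma_\mu\xi$ is the class in $E$ of the coordinatewise product $\beta\,\bar c_\mu\bar\xi$. Since $c_\mu$ is constant and $\partial_\mu\bar\xi_i=-h(c_\mu,\xi)$, we get
\begin{equation}\label{eq:curv}
(\partial_\mu\Gamma_\nu)\xi=-\beta\big(h(c_\mu,c_\nu)\,\xi+h(c_\mu,\xi)\,c_\nu\big)\quad\text{in }E.
\end{equation}

\smallskip\noindent\emph{Step 1: a pointwise inequality.} For a vector field $Y$ with components $Y^\mu\in E$, put $\delta Y:=(\partial_\mu+\Gamma_\mu)Y^\mu$, and define an ordinary vector field $Z$ by
\[
Z^\nu:=h(Y^\nu,\delta Y)-h(Y^\mu,\partial_\mu Y^\nu).
\]
Neither definition depends on the choice of affine coordinates. Differentiating,
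\[
\dv Z=h(\delta Y,\delta Y)-h(\partial_\nu Y^\mu,\partial_\mu Y^\nu)+h\big(Y^\mu,(\partial_\mu\Gamma_\nu)Y^\nu\big).
\]
Let $S:=c_\mu\otimes Y^\mu\in E\otimes E$, with transpose $S^t$. By \eqref{eq:curv}, the last term equals
\[
-\beta\big(h(c_\mu,c_\nu)h(Y^\mu,Y^\nu)+h(c_\mu,Y^\nu)h(c_\nu,Y^\mu)\big)=-\tfrac\beta2\,|S+S^t|^2_{h\otimes h}\le0 .
\]
If $Y^\mu=\partial_\mu w$ is a gradient, then $h(\partial_\nu Y^\mu,\partial_\mu Y^\nu)\ge0$ too, and so
\begin{equation}\label{eq:Bochner}
\dv Z\le h(\delta Y,\delta Y).
\end{equation}

\smallskip\noindent\emph{Step 2: a Neumann problem.} Let $\mathbf m$ be the Euclidean outer unit normal of $\partial C$, extend $G$ by zero to $\partial C$, and put $\zeta:=F^{-1}y\in E$. Consider the system
\[
\partial_\mu(h\,\partial_\mu w)=h\zeta\ \text{ in }C,\qquad\partial_{\mathbf m}w=(N\cdot\mathbf m)\,G\ \text{ on }\partial C,
\]
for $w:C\to E$. The form $\int_Ch(\partial_\mu w,\partial_\mu w)$ is coercive on $H^1(C;E)$ modulo constants, and the compatibility condition is exactly $F\zeta=y$. So a solution exists. The equation reads $\Delta w+\Gamma_\mu\partial_\mu w=\zeta$, so $w$ is smooth up to the boundary. For $Y^\mu:=\partial_\mu w$ we have $\delta Y=\zeta$, and \eqref{eq:Bochner} gives
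\begin{equation}\label{eq:flux}
\int_{\partial C}Z\cdot\mathbf m\ \le\ F(\zeta,\zeta)=F^{-1}(y,y).
\end{equation}

\smallskip\noindent\emph{Step 3: the boundary term.} On $\partial C\setminus\supp G$ the field $Y$ is tangent to $\partial C$. There $Z\cdot\mathbf m$ is the contraction of the second fundamental form of $\partial C$ with the positive semi-definite tensor $h(Y^\mu,Y^\nu)$. It is non-negative by convexity.

Near $\supp G$ we have $\partial C=M$ and $Y=GN+Y^\alpha e_\alpha$. The flux of $Z$ there is the integral of its $N$-component $Z^N$ against Riemannian volume. Put $Y^\top:=Y^\alpha e_\alpha$. By \eqref{eq:Gauss},
\[
D_{e_\alpha}Y=(\partial_\alpha G-Y^\alpha)N+KG\,e_\alpha+\nabla_{e_\alpha}Y^\top .
\]
Computing in the frame $(N,e_\alpha)$, we find
\begin{align*}
\delta Y&=(D_NY)^N+nKG+\dv Y^\top+\Gamma_NG+\Gamma_\alpha Y^\alpha,\\
Z^N&=h\big(G,\delta Y-(D_NY)^N\big)-h(Y^\alpha,\partial_\alpha G-Y^\alpha)\\
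&=nK\,h(G,G)+(D_Nh)(G,G)+\dv\big(h(G,Y^\alpha)e_\alpha\big)\\
&\qquad-2h(Y^\alpha,\partial_\alpha G)+h(Y^\alpha,Y^\alpha).
\end{align*}
The divergence term has compact support and integrates to zero. The last two terms are together at least $-h(\partial_\alpha G,\partial_\alpha G)$. Now \eqref{eq:flux} gives \eqref{eq:Colesanti}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X$ satisfy $\delta^1_XV_i=0$ for all $i$. Choose a bounded connected open set $U\subset M$ which contains $\supp X$ and meets every cell.

If $M=\S^n$, let $C:=\mathcal C$. Otherwise, in suitable affine coordinates $(z,t)\in\R^n\times\R$ we have $\mathcal C=\{t\ge\varphi(z)\}$, where $\varphi(z)$ is $|z|^2/2$ or $\sqrt{1+|z|^2}$. Let $C:=\{\varphi(z)-t+\chi(t)\le0\}$, where $\chi$ is smooth and convex, vanishes for $t\le R$, and grows superlinearly. For large $R$ this is a smooth compact convex body which coincides with $\mathcal C$ near $U$.

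We apply Proposition \ref{prop:Colesanti} to $G:=du(X)$ and let $\beta\to\infty$. The limits are computed as follows. Let $Y$ be a smooth compactly supported field on $M$ and let $\xi:M\to\R^q$ be smooth. Since $p_i\to1_{\Omega_i}$ boundedly and almost everywhere, \eqref{eq:dh} and \eqref{eq:div} give
\begin{equation}\label{eq:limit}
\int_Mh(\xi,du(Y))=-\sum_i\int_Mp_i\dv(\xi_iY)\ \longrightarrow\ -\sum_{i<j}\int_{\Sigma_{ij}}(\xi_i-\xi_j)\ip{Y,\n}.
\end{equation}

\smallskip\noindent\emph{Step 1: the right-hand side of \eqref{eq:Colesanti} tends to zero.} For constant $\xi$, \eqref{eq:limit} shows that $y(\xi)\to-\sum_i\xi_i\delta^1_XV_i=0$. It remains to bound $F$ from below.

Suppose that $\Sigma_{ij}$ meets $U$. The hyperplane $\{u_{ij}=0\}$ is transversal to $M$, so it contains an interior point of $C$ near which $u_i$ and $u_j$ exceed all other $u_l$. Near this point, $p_ip_j$ is bounded below on the slab $\{|u_{ij}|\le1/\beta\}$, whose volume is of order $1/\beta$. Thus $F(\xi,\xi)\ge\epsilon(\xi_i-\xi_j)^2$ for some $\epsilon>0$ and all large $\beta$.

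These pairs $\{i,j\}$ form a connected graph on $\{1,\ldots,q\}$, since $U$ stays connected when submanifolds of codimension at least $2$ are removed. So $F$ is uniformly positive definite on $E$, and $F^{-1}(y,y)\to0$.

\smallskip\noindent\emph{Step 2: the left-hand side.} By \eqref{eq:Hess}, $\partial_\alpha G=du(\nabla_\alpha X)-\ip{X,e_\alpha}b$. Hence
\[
h(\partial_\alpha G,\partial_\alpha G)=h\big(du(\nabla_\alpha X),du(\nabla_\alpha X)\big)-2h\big(b,du(\nabla_XX)\big)+|X|^2h(b,b).
\]
Since $D_Nu=b$ and $D_Xu=G$, the symmetry in \eqref{eq:dh} gives $(D_Nh)(G,G)=(D_Xh)(b,G)$. This derivative is tangent to $M$, so we may integrate by parts. Using $Xb=KG$ and $XG=du(\nabla_XX)-|X|^2b$, we get
\[
-\int_M(D_Nh)(G,G)=\int_M\Big[Kh(G,G)+h\big(b,du(\nabla_XX)\big)-|X|^2h(b,b)+h(b,G)\dv X\Big].
\]
The terms $h(b,b)$ cancel, and the left-hand side of \eqref{eq:Colesanti} equals
\[
\int_M\Big[h\big(du(\nabla_\alpha X),du(\nabla_\alpha X)\big)-(n-1)Kh(G,G)+h\big(b,du(X\dv X-\nabla_XX)\big)\Big].
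\]
Every term has the form treated in \eqref{eq:limit}, using a partition of unity and local frames for the first one. By \eqref{eq:jump}, the limit is
\[
\sum_{i<j}\int_{\Sigma_{ij}}\Big[\sigma_{ij}\Big(\sum_{\alpha=1}^n\ip{\nabla_\alpha X,\n}^2-(n-1)Kf^2\Big)-k_{ij}\psi\Big].
\]
Comparing with \eqref{eq:Q}, we have shown that
\begin{equation}\label{eq:almost}
Q(X)+\sum_{i<j}\sigma_{ij}\int_{\Sigma_{ij}}\ip{\nabla_\n X,\n}^2\ \ge\ 0 .
\end{equation}

\smallskip\noindent\emph{Step 3: removing the normal derivative.} The open set $O_{ij}:=\{\min(u_i,u_j)>u_l\ \forall l\ne i,j\}$ meets $\Sigma$ exactly in $\Sigma_{ij}$. Given $\theta_{ij}\in C_c^\infty(O_{ij};[0,1])$, put
\[
X':=X-\sum_{i<j}\theta_{ij}\,\sigma_{ij}^{-4}\,\ip{\nabla_{\nabla u_{ij}}X,\nabla u_{ij}}\;u_{ij}\nabla u_{ij}.
\]
Then $X'=X$ on $\Sigma$. So $X'$ also preserves volumes to first order, and $Q(X')=Q(X)$ by Proposition \ref{prop:Q}. On $\Sigma_{ij}$ we have $\ip{\nabla_\n X',\n}=(1-\theta_{ij})\ip{\nabla_\n X,\n}$. Apply \eqref{eq:almost} to $X'$ and let $\theta_{ij}\to1$ pointwise on $O_{ij}$. Dominated convergence gives $Q(X)\ge0$.
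\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Kusner}]
Regard $\Sigma$ as a subset of $\S^n$. If $M$ is non-compact then it has one end, so $M\setminus\Sigma$ has a single unbounded component, to which we add $\S^n\setminus M$. By Theorem \ref{thm:topology}, the components form a spherical Voronoi partition of $\S^n$, and hence of $M$, with unit tension on every interface. Theorem \ref{thm:main} applies.
\end{proof}

Corollary \ref{cor:chamber} follows from Theorem \ref{thm:main} and the lemma below. Stereographic projection from a point of the disconnected cell gives an empty chamber, and projection from a point of any other cell gives a disconnected bubble.

\begin{lemma}
There is a spherical Voronoi partition of $\S^3$ into $51$ cells, one of them disconnected, such that $\sigma_{ij}=1$ whenever $u_i$ and $u_j$ are both maximal at some point. In particular, its boundary is a spherical Plateau cluster.
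\end{lemma}

\begin{proof}
Write $x=(\omega,z,t)\in\R^3\times\R\times\R$, so that $t=\sqrt{|\omega|^2+z^2}$ on $\LL$, and put $T:=\sqrt3\,t$. We identify vectors with linear functions. Call two of them \emph{neighbors} if their difference has square norm $2$; at the end all of them are divided by $\sqrt2$.

Start with the function $0$ and the orbits, under signed permutations of $\omega$, of
\[
v_1:=\omega_2+2\omega_3-T,\qquad v_2:=\tfrac76(\omega_1+\omega_2+\omega_3)-\tfrac56T,\qquad v_3:=4\omega_3-2T .
\]
These orbits have $24$, $8$ and $6$ elements. They correspond to the vertices, hexagons and squares of a truncated octahedron. The pairs $\{0,v_1\}$, $\{0,v_2\}$, $\{v_1,v_2\}$ and $\{v_1,v_3\}$ are neighbors. Also, $v_1$ is a neighbor of its images under $\omega_1\leftrightarrow\omega_2$ and $\omega_2\leftrightarrow\omega_3$.

We determine which functions can be maximal together. At the two poles $\omega=0$, only the function $0$ is maximal. Elsewhere we may assume that $0\le\omega_1\le\omega_2\le\omega_3$ and $\omega_3>0$. The largest members of the orbit of $v_m$ are then the images of $v_m$ under the stabilizer of $\omega$.
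\begin{itemize}
\item If $v_2$ is maximal, then $v_2\ge v_1$ and $v_2\ge0$ give $5\omega_3-\omega_2-7\omega_1\le T\le\frac75(\omega_1+\omega_2+\omega_3)$. Hence $3\omega_3\le2\omega_2+7\omega_1$, so $\omega_1>0$ and $\omega_2\ge\omega_3/3$. In particular, the stabilizer fixes $v_2$.
\item If $v_3$ is maximal, then $v_3\ge v_1$ and $T\ge\sqrt3\,\omega_3$ give $\omega_2\le(2-\sqrt3)\omega_3<\omega_3/3$. So the stabilizer fixes $v_3$, and $v_2$ is not maximal. If $0$ is maximal as well, then $v_1=\omega_2\le0$, so $\omega_1=\omega_2=0$.
\item If $\omega_1=\omega_2=\omega_3$, then $v_2>v_1$. If $\omega_1=\omega_2=0$, then $2v_1=v_3$, so $v_1$ is maximal only if $v_3=0$. In all other cases the stabilizer orbit of $v_1$ is $v_1$ alone or a pair of neighbors.
\end{itemize}
Thus the maximal functions are pairwise neighbors, except on the rays through $x_\pm:=((0,0,\sqrt3),\pm1,2)$ and their images, $12$ rays in all.

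Put $w:=2\omega_3-T$. At $x_\pm$ the maximal functions are the six functions $w\pm\omega_1$, $w\pm\omega_2$, $w\pm w$, and $\omega_1,\omega_2,w$ are orthonormal. The functions $\ell_\pm:=\ip{x_\pm,\cdot}$ are null and orthogonal to these three, and $\ip{\ell_+,\ell_-}=-2$. So for $\lambda>0$,
\[
v_4:=w+\lambda\ell_+-\frac1{4\lambda}\ell_-
\]
is a neighbor of all six. We have $v_4(x_+)>0$, and $\{v_4\ge0\}$ shrinks to the ray through $x_+$ as $\lambda\to\infty$. Fix a large $\lambda$, and add the $12$ images of $v_4$ under signed permutations of $\omega$ and $z\mapsto-z$. Wherever $v_4$ is maximal, only the six functions above can be maximal with it. On the $12$ exceptional rays the new function alone is maximal. Hence the maximal functions are now pairwise neighbors everywhere.

All $51$ cells are non-empty. The function $0$ is the unique maximum at the poles, and $v_4$ at $x_+$. So are $v_1$, $v_2$, $v_3$ at the points with $z=0$ and $\omega=(0,1,2)$, $(1,1,1)$, $(0,0,1)$, respectively.

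Finally, the cell of $0$ misses the equator $\{z=0\}$. Write $\omega=a_1(0,0,1)+a_2(0,1,1)+a_3(1,1,1)$ with $a_m\ge0$. On the equator, $T=\sqrt3\,|\omega|\le\sqrt3\,a_1+\sqrt6\,a_2+3a_3$, and so
\[
v_1\ge(2-\sqrt3)a_1+(3-\sqrt6)a_2 .
\]
Thus $v_1>0$ unless $a_1=a_2=0$, in which case $v_2>0$. Since the cell of $0$ contains both poles, it is disconnected.
\end{proof}

\end{document}
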